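\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\Ba}{\mathbf{Bad}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{lemm}[theo]{\sc Lemma}
\newtheorem{coro}[theo]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\sc Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Translation flows and Schmidt games]{Badly approximable targets of translation flows and Schmidt games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tseng proved that the badly approximable targets of any circle rotation form a winning set. We show that his theorem holds for all directional flows on a translation surface if and only if the orbit closure of the surface has rank one. For almost every interval exchange of genus at least two, almost every orbit has no badly approximable target at all.
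\end{abstract}

\maketitle

\section{Introduction}

Write $\|\cdot\|_\ZZ$ for the distance to the nearest integer. For $\theta\in\RR$, the \textbf{badly approximable targets} of the rotation by $\theta$ are the points of
\[\Ba_\theta:=\Big\{x\in\RR \;\Big|\; \inf_{q\in\ZZ\setminus\{0\}}|q|\,\|\theta q-x\|_\ZZ>0\Big\}.\]
Bugeaud, Harrap, Kristensen and Velani~\cite{BHKV} showed that this set has full Hausdorff dimension, and Tseng~\cite{Ts} proved that it is $1/8$-winning. No condition on $\theta$ is needed. The winning property was extended to arbitrary systems of linear forms in~\cite{Mo,ET,BFK}. Broderick, Fishman and Simmons~\cite{BFS} strengthened it to hyperplane absolute winning, which on the line is absolute winning in the sense of McMullen. All of these results concern translations of tori.

A rotation is the return map of a linear flow on a flat torus, and the same question can be asked on any compact translation surface $X$. Let $d$ be the flat metric and $\phi_t$ the unit speed flow in a direction $\psi$. Call $p\in X$ \textbf{admissible} if $\phi_t(p)$ is defined for all $t\ge0$, and put
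\[\Ba_\psi(p):=\Big\{x\in X\;\Big|\;\liminf_{t\to\infty}t\,d(\phi_t(p),x)>0\Big\}.\]
The return maps are now interval exchanges. For an ergodic interval exchange $T$, Boshernitzan and Chaika~\cite{BC} proved that $\liminf n|T^ny-x|=0$ for almost every pair $(x,y)$; see also~\cite{Ch}. Thus these sets are typically null. Chaika, Cheung and Masur~\cite{CCM} have played Schmidt games on translation surfaces, but their winning sets consist of directions. To our knowledge, it was not known in higher genus whether $\Ba_\psi(p)$ must be winning, or even nonempty. In this note we find exactly the surfaces to which Tseng's theorem extends.

\subsection{Statement of results}
A \textbf{transversal} is an embedded compact segment which avoids the singularities and is not parallel to $\psi$. The games and the rank are recalled in Subsection~\ref{subsecBack}.

\begin{theo}\label{thmMain}
Let $X$ be a translation surface and $\cM$ its $GL_2^+(\RR)$-orbit closure.
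\begin{enumerate}[\rm(a)]
\item If $\cM$ has rank one, then for every direction $\psi$ and every admissible $p$, the set $\Ba_\psi(p)$ is absolute winning in every transversal.
\item If $\cM$ has rank at least two, there is an integer $r=r(\cM)$ such that, for almost every $\psi$ and almost every $(p_1,\dots,p_r)\in X^r$,
\[\Ba_\psi(p_1)\cap\dots\cap\Ba_\psi(p_r)=\emptyset.\]
Consequently, for almost every $\psi$ and almost every $p$, the set $\Ba_\psi(p)$ is not winning in any transversal.
\end{enumerate}
\end{theo}

\begin{coro}
The sets $\Ba_\psi(p)$ are winning in all transversals, for all $\psi$ and all admissible $p$, if and only if $\cM$ has rank one.
\end{coro}

Tseng's theorem, in its absolute winning form, is the case $X=\RR^2/\ZZ^2$ of (a): intersect the sets for the directions $\pm(\theta,1)$ and discard the orbit itself. Branched covers of tori reduce to that case. But (a) also applies to all lattice surfaces, such as the regular octagon, and to the eigenforms of Calta and McMullen (see~\cite{Wr}).

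For a typical surface of higher genus, a single orbit already leaves no target.

\begin{theo}\label{thmIET}
Let $\pi$ be an irreducible permutation whose suspensions have genus at least two. For almost every interval exchange $T$ of $[0,1)$ with permutation $\pi$, and almost every $y$,
\[\liminf_{n\to\infty}n\,|T^ny-x|=0\qquad\text{for \textbf{every} }x\in(0,1).\]
If $\cM$ is a connected component of a stratum in genus at least two, one can take $r=1$ in Theorem~\ref{thmMain}(b).
\end{theo}

This cannot be extended to all orbit closures of higher rank.

\begin{theo}\label{thmCover}
There is a translation surface with orbit closure of rank at least two on which $\Ba_\psi(p)\neq\emptyset$ for every $\psi$ and every admissible $p$.
\end{theo}

\subsection{Background on winning sets and translation surfaces}\label{subsecBack}
In Schmidt's $(\alpha,\beta)$-game~\cite{Sch} on an interval $I$, Black and White take turns picking nested closed intervals. White shrinks the length by the factor $\alpha$ and Black by the factor $\beta$. A set is \textbf{$\alpha$-winning} if, for every $\beta$, White can force the limit point into it, and \textbf{winning} if this holds for some $\alpha$.

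In the absolute game~\cite{Mc} with parameter $0<\beta<1/3$, White answers Black's interval $B_j$ by deleting an interval of length at most $\beta|B_j|$. Black must then pick $B_{j+1}$ in what is left of $B_j$, with $|B_{j+1}|\ge\beta|B_j|$. A set is \textbf{absolute winning} if, for every $\beta$, White can force $\bigcap B_j$ to meet it. We use the following facts.\medskip

\noindent$\bullet$ Finite intersections of winning sets are winning, and hence nonempty.

\noindent$\bullet$ Absolute winning sets are $\alpha$-winning for all $\alpha<1/2$. They are stable under countable intersections and under removal of countable sets.\medskip

See~\cite{Yo} for the basics of translation surfaces. We write $\Sigma$ for the set of singular and marked points, $\omega$ for the holomorphic form, and $g_s=\diag(e^s,e^{-s})$. Closed geodesics always avoid $\Sigma$, and a \textbf{cylinder} is a maximal annulus of parallel closed geodesics.

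By~\cite{EMM}, $\cM$ is given locally in period coordinates by $V\otimes\mathbb C$, for a subspace $V\subset H^1(X,\Sigma;\RR)$. (At a self-crossing of $\cM$ we fix a branch.) The \textbf{rank} of $\cM$ is half the dimension of the image of $V$ in $H^1(X;\RR)$; tori have rank one. Two parallel cylinders belong to the same \textbf{class} if their core curves define proportional functionals on $V$. For the cylinders of a class, write $h_i$ for the heights, $c_i$ for the circumferences, and $\gamma_i^*\in H^1(X,\Sigma;\ZZ)$ for intersection with the coherently oriented core curves. We use these results.

\begin{enumerate}[(T1)]
\item On any surface, the directions of closed geodesics are dense~\cite{Ma2}. A surface of area one has a cylinder of circumference at most $L$ and height at least $1/L$, where $L$ depends only on the stratum~\cite{Vo}.
\item For every class, $\sum h_i\gamma_i^*\in V$. Applying to all cylinders of the class a matrix of positive determinant which fixes their core vectors gives a surface in $\cM$ (\cite{Wr}; see also \cite[Section 4]{MW}).
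\item In rank one, every direction containing a cylinder is periodic. In higher rank, some surface in $\cM$ has two parallel cylinders in different classes~\cite{Wr}.
\item The ratios $c_i/c_j$ within a class lie in a finite set depending only on $\cM$. There is also a finite collection of rational subspaces, depending only on $\cM$, with the following property. For every class, some member $\Lambda$ of the collection contains the vector of moduli $(h_i/c_i)$ and satisfies $\sum t_ic_i\gamma_i^*\in V$ for all $(t_i)\in\Lambda$ (\cite[Theorem 5.1]{MW}; see also \cite[Theorem 5.3]{CW}).
\item Given two nonparallel classes, all core curves of the first have the same proportion of their length inside the second. (Evaluate the element of $V$ from (T2) on them; cf.~\cite{NW}.)
\item Let $X$ have area one. For almost every $\psi$ the flow is ergodic~\cite{KMS} and, after rotating $\psi$ to the vertical, $g_sX$ accumulates as $s\to\infty$ at every surface of area one in $\cM$~\cite{CE}.
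\end{enumerate}

\subsection{The setup}
A linear map changes $t$ and $d$ by bounded factors, so it preserves the sets $\Ba_\psi(p)$. We may therefore assume that $X$ has area one and that $\phi_t$ is the upward vertical flow, and we write $\Ba(p)$.

Let $Y$ be a surface and $\e>0$. Take $0<t_0<t_1$ and points $p_1,\dots,p_r$ whose trajectories are defined on $[0,t_1]$. Let $G(Y,\mathbf p)$ be the set of points joined to some $\phi_t(p_i)$, with $t_0<t<t_1$, by a horizontal segment in $Y\setminus\Sigma$ of length less than $\e/t$. We call $Y$ \textbf{$(r,\e)$-covered} if these data can be chosen so that $Y\setminus G(Y,\mathbf p)$ is contained in finitely many nonhorizontal segments. Rescaling $Y$ to area one divides $\e$ by the area of $Y$.

\begin{lemm}\label{lemmTransfer}
Suppose that the vertical flow on $X$ is ergodic and that, for every $\e>0$, $g_sX$ accumulates as $s\to\infty$ at an $(r,\e)$-covered surface in its stratum. Then $\bigcap_i\Ba(q_i)=\emptyset$ for almost every $\mathbf q\in X^r$.
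\end{lemm}

\begin{proof}
Fix $\e$, and let $X_k=g_{s_k}X\to Y$, where $s_k\to\infty$ and $Y$ is $(r,\e)$-covered with data $\mathbf p,t_0,t_1$. There are piecewise affine homeomorphisms $f_k:Y\to X_k$ which respect $\Sigma$ and whose derivatives tend to the identity. Put $\rho=\e/t_1$. We claim that there are neighborhoods $U_i$ of $p_i$ such that, for large $k$ and admissible $q_i\in f_k(U_i)$, every horizontal segment of length $\rho$ in $X_k\setminus\Sigma$ meets $G(X_k,\mathbf q)$.

Otherwise, along a subsequence, there are tuples $\mathbf q^k$ with $f_k^{-1}\mathbf q^k\to\mathbf p$ and such segments $J_k$ missing $G(X_k,\mathbf q^k)$. The paths $f_k^{-1}J_k$ subconverge to a horizontal path of length $\rho$ in $Y$. This path contains a point $z\in G(Y,\mathbf p)$. The vertical-then-horizontal path from $p_i$ to $z$ avoids $\Sigma$, and the inequalities defining $G$ are strict. So this path persists under small changes of the surface and of its endpoints. Hence $J_k$ meets $G(X_k,\mathbf q^k)$ for large $k$, a contradiction.

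For $\mathbf q$ as in the claim, a dense set of points of $X_k$ is thus within horizontal distance $2\e/t$ of some $\phi_t(q_i)$ with $t_0<t<t_1$. Apply $g_{-s_k}$ and take the closure. We find that, for every $x\in X$,
\[t\,d(\phi_t(q_i),x)\le2\e\quad\text{for some $i$ and some }t\in[e^{s_k}t_0,e^{s_k}t_1].\]
The measures of the sets $\prod_if_k(U_i)$ are bounded below, so a set of $\mathbf q$ of positive measure lies in infinitely many of them. For these $\mathbf q$,
\[\min_i\,\liminf_{t\to\infty}t\,d(\phi_t(q_i),x)\le2\e\quad\text{for all }x\in X.\]
This property is unchanged if each $q_i$ is moved along its trajectory. That action of $\RR^r$ on $X^r$ is ergodic, so the property holds for almost every $\mathbf q$. Let $\e\to0$ along a sequence.
\end{proof}

\section{A proof of Theorem~\ref{thmMain}(a)}

We follow the dual approach of Cassels used in~\cite{BHKV,Mo,BFK}, with cylinders in place of best approximations. The first lemma is a version of the halving strategy of~\cite{BFK,BFS}.

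\begin{lemm}\label{lemmGame}
Let $E_0,E_1,\dots$ be subsets of a compact interval $I$. Suppose that, for all $k$, every interval of length $2^{-k}$ contains at most $N$ points of $E_k$. Then $\{x\in I\mid\inf_k2^k\dist(x,E_k)>0\}$ is absolute winning.
\end{lemm}

\begin{proof}
We may discard the countable set $\bigcup E_k$, so it is enough to obtain a positive lower limit as $k\to\infty$. Given $\beta$, choose $n$ with $2^n>3N(1+n\log_2\beta^{-1})$ and put $\rho_s=\beta^{ns}|B_1|$. Stage $s$ consists of the moves with $\rho_{s+1}<|B_j|\le\rho_s$; there are at least $n$ of them.

At the start of stage $s\ge1$, White lists the points within $\rho_s$ of the current interval which belong to some $E_k$ with $\rho_s<2^{-k}\le\rho_{s-1}$. There are fewer than $2^n$ of them. At each move White deletes the interval of length $\beta|B_j|$ centered at a median of the list. Black must go to one side of it. The median and the listed points on the other side are then at distance at least $\beta\rho_{s+1}/2$ from all later intervals, and White strikes them out. After $n$ moves the list is empty. When there is nothing on the list, White deletes the center of $B_j$, so that every stage ends. The limit point $x$ satisfies $\dist(x,E_k)\ge\frac12\beta^{2n+1}2^{-k}$ whenever $2^{-k}\le|B_1|$.
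\end{proof}

The next lemma replaces the fact that two independent integer vectors have determinant at least one in absolute value.

\begin{lemm}\label{lemmDet}
If $\cM$ has rank one, there is $\kappa>0$ with the following property. Let $v$ be the holonomy of a closed geodesic of $X$. Let $\gamma$ be a closed polygonal curve in $X\setminus\Sigma$ along which $\det(v,\dot\gamma)$ is nonnegative and not identically zero. Then $\det(v,\hol\gamma)\ge\kappa$.
\end{lemm}

\begin{proof}
For a torus take $\kappa=1$. Otherwise rotate $v$ to the positive horizontal direction. By (T3), $X$ decomposes into horizontal cylinders, and $|v|=c_j$ for some $j$. The image of $V$ in absolute cohomology is spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$, so these cylinders form one class.

Fix once and for all a basis of each subspace in (T4). Since $\sum(h_i/c_i)c_i^2=1$, some basis vector $(t_i)$ of $\Lambda$ has $\sum t_ic_i^2\ne0$. The element $\sum t_ic_i\gamma_i^*$ of $V$ vanishes on horizontal core curves. On absolute homology it is therefore a multiple of $\operatorname{Im}\omega$, and the cup product with $\operatorname{Re}\omega$ shows that the factor is $\sum t_ic_i^2$.

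The curve $\gamma$ passes upward from cylinder to cylinder. Its itinerary thus contains a cycle $Z$ of distinct cylinders, the top of each sharing a saddle connection with the bottom of the next. Some closed curve $\gamma_Z$ crosses each cylinder of $Z$ once and crosses no others. Hence
\[\det(v,\hol\gamma)\ge c_j\sum_{i\in Z}h_i=c_j\int_{\gamma_Z}\operatorname{Im}\omega=\frac{c_j\sum_{i\in Z}t_ic_i}{\sum_it_ic_i^2}.\]
The last expression is positive, and by (T4) it takes only finitely many values.
\end{proof}

Now fix $p$ and a transversal $I$, which we may take to be horizontal. For the holonomy $v=(a,b)$ of a closed geodesic, let $\Gamma_v$ be the union of the saddle connections parallel to $v$ and the leaf through $p$ parallel to $v$. By (T3), $X\setminus\Gamma_v$ is a union of open flat annuli. The number of leaves in $\Gamma_v$ and the number of cylinders parallel to $v$ are bounded in terms of the genus.

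Consider those $v$ with $b>0$, $|a|\le L$ and $|ab|\le L^2$. Let $\cV_0$ be the finite set of them with $b<2$. For $k\ge1$, let $\cV_k$ consist of those with $2^k\le b<2^{k+1}$. The slopes $a/b$ occurring in $\cV_k$, $k\ge1$, have absolute value at most $L^24^{-k}$, and by Lemma~\ref{lemmDet} distinct slopes differ by at least $\kappa4^{-k-1}$. So $\#\cV_k$ is bounded.

If $v\in\cV_k$ and two points of $I$ lie on one leaf of $\Gamma_v$, close up the segment between them along that leaf. Lemma~\ref{lemmDet} shows that they are at least $\kappa2^{-k-1}$ apart. Hence Lemma~\ref{lemmGame} applies to
\[E_k:=\partial I\cup\bigcup_{v\in\cV_k}(\Gamma_v\cap I).\]
It remains to show that $x\in\Ba(p)$ whenever $x\in I$ and $\inf_k2^k\dist(x,E_k)>0$.

For such $x$ and $v\in\cV_k$, the open horizontal segment of radius $\dist(x,E_k)$ about $x$ lies in one annulus of $X\setminus\Gamma_v$. So every path from $x$ to $\Gamma_v$ satisfies
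\[\int|\det(v,dz)|\ge b\dist(x,E_k)\ge c,\]
with $c>0$ independent of $k$ and $v$.

Let $t$ be large and put $T=2Lt/c$. Applying (T1) to $\diag(T,1/T)X$ gives a closed geodesic on $X$ whose holonomy $v=(a,b)$ satisfies $|a|\le L/T$ and $|v|\le LT$. Lengths of closed geodesics on $X$ are bounded below, so $b\ne0$ for large $t$. Up to sign, $v$ then lies in some $\cV_k$. Go from $x$ to $\phi_t(p)$ by a shortest path, and then down the trajectory to $p\in\Gamma_v$. This gives
\[c\le LT\,d(\phi_t(p),x)+Lt/T,\]
and so $t\,d(\phi_t(p),x)\ge c^2/(4L^2)$. This proves (a).

\section{A proof of Theorem~\ref{thmMain}(b)}\label{secHigher}

Let $\cM$ have rank at least two. We shall construct $(r,\e)$-covered surfaces in $\cM$, with $r$ independent of $\e$. The idea is to move nearly all of the area from one part of a tiled surface to another in small installments, each of which passes through a few very thin tiles. Small exchanges of area are familiar from constructions of nonergodic directions, such as~\cite{CM}. Our twists are those of Penner's construction~\cite{Pe}, in a flat form close to the staircase moves of~\cite{DU}.

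\subsection{A chain of four classes}

\begin{lemm}\label{lemmChain}
Some $Y_0\in\cM$ is periodic both horizontally and vertically, and has vertical classes labeled $1,3$ and horizontal classes labeled $2,4$ such that $1$ meets $2$, $2$ meets $3$ and $3$ meets $4$, while $1$ and $4$ are disjoint. Moreover, within each horizontal or vertical class of $Y_0$ the moduli are commensurable.
\end{lemm}

\begin{proof}
A small perturbation of the surface in (T3) has two disjoint nonparallel cylinders. After a linear map, one is horizontal and the other is vertical. Among the surfaces in $\cM$ with such a disjoint pair, choose $Y_0$ with the largest total number of horizontal and vertical cylinders. Suppose that its horizontal flow has a minimal component $W$.

We first find a closed geodesic in $W$. Cut $W$ out along the horizontal saddle connections. Its upper and lower boundaries have the same length, so we can glue them to each other by a piecewise translation. Mark the endpoints of the seams. For large $s$, the map $g_{-s}$ makes all seams arbitrarily short, and then the middle curve of the cylinder given by (T1) misses them. This curve is a closed geodesic in $W$, necessarily nonhorizontal. Let $\cE$ be the class of its cylinder on $Y_0$, and let $v$ be its holonomy. By (T5), $\cE$ misses all horizontal cylinders.

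For small $s$, apply $A_sz=z+s\det(v,z)(0,1)$ to the cylinders of $\cE$. By (T2) we stay in $\cM$. The horizontal cylinders are untouched. The vertical cylinders survive because $A_s$ preserves the first coordinate.

Now glue the original cylinders of $\cE$ directly to each other, attaching the point where a horizontal trajectory leaves $\cE$ to the point where it next enters. This gives a finite union of translation surfaces. The directions of $A_s^{-1}(1,0)$ fill an interval, so by (T1) one of them contains a closed geodesic of this union. For that $s$, the deformed surface has a closed horizontal trajectory crossing $\cE$. It thus has an additional horizontal cylinder, contrary to the choice of $Y_0$. Hence $Y_0$ is horizontally periodic, and by symmetry it is vertically periodic.

Join a horizontal and a vertical class when they meet. This bipartite graph is connected. By (T5), the classes of our disjoint pair are not adjacent, so their distance is at least three. Label by $1,2,3,4$ the first four vertices of a shortest path from the vertical one to the horizontal one.

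Finally, by (T4) we may change the heights in a class slightly, staying in $\cM$, so that its moduli become rational. This preserves the horizontal and vertical cylinders, their classes and intersections, and the ratios of circumferences within each class. We can therefore treat the classes one after another.
\end{proof}

\subsection{Twists}
The horizontal and vertical saddle connections cut $Y_0$ into rectangles, which we call \textbf{tiles}. Their vertices, the \textbf{corners}, include $\Sigma$. For each horizontal or vertical class $a$, choose a \textbf{width} $w_a>0$ and a \textbf{height} $y_a>0$. Put $e_a=(-w_a,y_a)$ if $a$ is horizontal, and $e_a=(w_a,y_a)$ if $a$ is vertical.

Replace each tile lying in cylinders $i\in a$ and $j\in b$ by the parallelogram with sides $h_ie_a$ and $h_je_b$; we say that it has \textbf{type} $ab$. Here and below $h_i$ and $c_i$ refer to $Y_0$. The periods of the resulting surface $Y(e)$ are $\sum_ae_a\sum_{i\in a}h_i\gamma_i^*$. Join $e$ by a line segment to the vectors $(0,1)$ and $(1,0)$, which give $Y_0$. The tiles stay nondegenerate along the way, so (T2) shows that $Y(e)\in\cM$.

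Let $N_{ab}$ be the proportion of a core curve of class $a$ lying in a transverse class $b$ on $Y_0$, as in (T5). Put $N_{ab}=0$ for parallel classes. Choose $\mu_a>0$ with $\mu_ah_i/c_i\in\ZZ$ for all $i\in a$, and set $K_{ab}=\mu_aN_{ab}$. The \textbf{twist} $\tau_a^n$ changes only $e_a$, and does so by
\begin{equation}\label{eqTwist}
w_a\mapsto w_a-n\sum_bK_{ab}w_b,\qquad y_a\mapsto y_a+n\sum_bK_{ab}y_b.
\end{equation}

As long as the widths stay positive, a twist gives a new tiling of the same surface. Indeed, the tiles of a cylinder $i\in a$ form an annulus. Its universal cover is the planar region between a broken line with period $c_i\sum_bN_{ab}e_b$ and the translate of that line by $h_ie_a$. The twist adds an integer number of periods to $h_ie_a$, which changes neither the region nor its gluings. In particular, $\tau_a^n$ preserves the corners, the union of the tiles of class $a$, and each tile outside that union.

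A \textbf{round} is a sequence $\tau_1^m,\tau_2,\tau_4^n,\tau_3$, performed in this order. Its \textbf{middle} is the moment just after $\tau_2$. The next lemma concerns only the recursion \eqref{eqTwist}, with $w_b=y_b=0$ for $b\notin\{1,2,3,4\}$. Recall that $K_{14}=K_{41}=0$, and put $C=\max(2K_{21}/K_{23},\,1+1/K_{21})$.

\begin{lemm}\label{lemmRounds}
For every $0<\delta<1$ there is a finite sequence of rounds, with all four widths positive throughout, such that:
\begin{enumerate}[\rm(i)]
\item initially $(y_1,y_2,y_3,y_4)=(1,1,1,\frac12)$, $w_1>\frac12$ and $w_2+w_3+w_4<2\delta$;
\item in the middle of every round, $(w_2+w_3)(y_2+y_3)<C\delta$;
\item initially and in the middle of every round, $w_1>w_2$ and $w_4>w_3$;
\item in the middle of the last round, $(w_1+w_2)(y_1+y_2)<C\delta$.
\end{enumerate}
\end{lemm}

\begin{proof}
Heights are determined forward from their initial values, and widths backward from their final values. Both recursions have nonnegative coefficients. Allowing zero widths for the moment, we construct $k$ rounds satisfying (i)--(iii) whose final widths $(u,0,0,v)$ and final heights satisfy
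\[u,v>0,\qquad uy_2<2(1-\delta)^k.\]
For $k=0$, take the widths $(1,0,0,\delta)$.

Given $k$ such rounds, let $m$ be large and append a round with final widths $(u',0,0,v')$, where
\[u'=\frac{(1-\delta)u}{mK_{12}K_{21}},\qquad v'=\frac{\delta u}{mK_{12}K_{23}K_{34}},\qquad n=\Big\lfloor\frac v{K_{43}K_{34}v'}\Big\rfloor.\]
Running \eqref{eqTwist} backward, the widths at the start of the new round are
\[\Big(u+u',\ \frac u{mK_{12}},\ K_{34}v',\ v'+nK_{43}K_{34}v'\Big).\]
They tend to $(u,0,0,v)$ as $m\to\infty$. So the strict inequalities for the earlier rounds persist.

In the middle of the new round, $w_1=u'$ and $w_2=0$, while $w_3$ and $w_4$ are as displayed. This gives (iii). The height $y_3$ has not yet changed, and
\[y_1'=y_1+mK_{12}y_2,\qquad y_2'=y_2+K_{21}y_1'+K_{23}y_3.\]
Therefore, as $m\to\infty$,
\[K_{34}v'(y_2'+y_3)\to\frac{K_{21}}{K_{23}}\,\delta uy_2<C\delta,\qquad u'y_2'\to(1-\delta)uy_2<2(1-\delta)^{k+1}.\]
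This completes the induction.

Stop at a $k\ge1$ with $2(1-\delta)^k<\delta$. Since $y_1'\le y_2'/K_{21}$, (iv) holds. Finally, replace the two zero final widths by small positive numbers. All widths become positive and all the inequalities persist.
\end{proof}

\subsection{The covering}
Fix $\delta$ and the rounds of Lemma~\ref{lemmRounds}. Give every class other than $1,2,3,4$ width and height $\eta>0$. Keep the initial heights and the final widths of the classes $1,2,3,4$, and recompute the rest from \eqref{eqTwist}. As $\eta\to0$ these numbers converge to those of the lemma, so (i)--(iv) hold for small $\eta$. We obtain finitely many tilings of a single surface $Y\in\cM$. By (i), its area is bounded below independently of $\delta$.

Call the following tiles \textbf{good}: the initial tiles of types $23$ and $34$, the tiles of type $23$ in the middle of each round, and the tiles of type $12$ in the middle of the last round. If a good tile $D$ has horizontal extent $a_D$ and vertical extent $b_D$, then $a_Db_D<C'\delta$, where $C'$ depends only on $Y_0$. Fix $\zeta>0$ such that, for all good $D$ and all small $\eta$,
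\begin{equation}\label{eqZeta}
(a_D+\zeta)(b_D+4\zeta)<2C'\delta.
\end{equation}

\begin{lemm}\label{lemmDense}
For small $\eta$, every ball of radius $\zeta$ in $Y$ meets a good tile.
\end{lemm}

\begin{proof}
Tiles of types other than $12$, $23$ and $34$ have area $O(\eta)$. Up to such tiles, $\tau_1^m$ preserves the union of the tiles of type $12$, and $\tau_2$ preserves the union of those of types $12$ and $23$. The twists $\tau_4^n$ and $\tau_3$ do not affect the tiles of type $12$. So, outside a set of area $O(\eta)$, a point which starts in a tile of type $12$ either stays in such tiles until the end, or lies in a tile of type $23$ in the middle of some round. Thus the good tiles cover $Y$ up to area $O(\eta)$.

On the other hand, every point is within $O(\eta)$ of an initial tile of type $12$, $23$ or $34$. To see this, note that by (T5) every annulus of class $1$, $2$, $3$ or $4$ contains such a tile, and its remaining tiles have length $O(\eta)$ along the annulus. The tiles outside these annuli have diameter $O(\eta)$, and $Y$ is connected.

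The initial tiles of types $12$, $23$ and $34$ do not degenerate as $\eta\to0$. Hence the area of a ball of radius $\zeta$ is bounded below independently of $\eta$, and the lemma follows.
\end{proof}

Fix such an $\eta$, and let $x\in Y$ not be a corner. Say that the $(a,b)$-box below $x$ is \textbf{free} if a local translation maps $[-a,a]\times[-b,0]$ into the complement of the corners and sends $0$ to $x$.

For some good $D$, the $(a_D+\zeta,b_D+3\zeta)$-box below $x$ is not free. This is clear if the $(\zeta,3\zeta)$-box is not free. If that box is free, it contains a ball of radius $\zeta$, and hence a point of a good tile $D$. The segment in $D$ from that point to the lowest vertex of $D$ stays in the larger box and ends at a corner.

Growing the box until it first touches a corner, we find an immersed rectangle, possibly degenerate, of width at most $a_D+\zeta$ and height at most $b_D+3\zeta$. It has $x$ as an upper vertex and a corner as the opposite vertex, and it contains no other corner. Unless $x$ lies on one of finitely many vertical segments, its width is positive. Its lower side then lies along a horizontal ray issuing from that corner.

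Let $r$ be the number of horizontal rays issuing from the corners. It is twice the number of tiles, so it depends only on $Y_0$. For each such ray choose an admissible point $p_i$ such that $\phi_\zeta(p_i)$ lies on the ray, very close to the corner. We take it so close that, over the bounded range of heights in question, no singularity lies strictly between this trajectory and the vertical line above the corner.

For the appropriate $i$, the point $x$ is then joined to some $\phi_t(p_i)$, with $\zeta\le t\le b_D+4\zeta$, by a horizontal segment in $Y\setminus\Sigma$ of length at most $a_D+\zeta$. By \eqref{eqZeta}, $Y$ is $(r,2C'\delta)$-covered. Since $\delta$ is arbitrary, (T6) and Lemma~\ref{lemmTransfer} give the first assertion of (b).

For the second, fix a direction in which the first holds. The sets $\Ba(p)$ are invariant under the flow. So if one of them is winning in some transversal, it is winning in a member of a fixed countable family of horizontal transversals. Suppose that, for some member $I$, the set $A$ of those $p$ for which $\Ba(p)$ is winning in $I$ has positive outer measure. Then $A^r$ has positive outer measure, and $\bigcap_i\Ba(p_i)\ne\emptyset$ for all $\mathbf p\in A^r$. This contradicts the first assertion, and (b) is proved.

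\section{A proof of Theorem~\ref{thmIET}}

Let $\cH_\pi$ be the component of a stratum, possibly with marked points, which contains the suspensions of $\pi$. It depends only on the Rauzy class of $\pi$, and every component arises in this way~\cite{Yo}. It suffices to show that $\cH_\pi$ contains $(1,\e)$-covered surfaces of area one for every $\e>0$.

Indeed, the assertion about $\cM$ then follows from (T6) and Lemma~\ref{lemmTransfer}. Moreover, by~\cite{Ma1,Ve}, almost every $T$ is ergodic and has a suspension whose forward $g_s$-orbit accumulates at every surface of area one in $\cH_\pi$. On this suspension, Lemma~\ref{lemmTransfer} gives $\Ba(p)=\emptyset$ for almost every $p$. By invariance under the flow, the same holds for almost every point $y$ of the base interval. The return times are bounded below, so $\liminf n|T^ny-x|=0$ for all $x\in(0,1)$.

\subsection{Case: $\pi=(4\,3\,2\,1)$}
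Here $\cH_\pi=\cH(2)$. In Section~\ref{secHigher}, take for $Y_0$ the L-shaped surface made of three unit squares. It has exactly four classes, each a single cylinder, and we may take all nonzero $K_{ab}$ equal to $1$, so that $C=2$. There are three tiles $P,R,Q$, of types $12,23,34$. The tile $P$ closes up to a cylinder with core vector $e_2$, and $Q$ to one with core vector $e_3$. The boundaries of both cylinders are sides of $R$.

Let $Y$ be the surface given by Lemma~\ref{lemmRounds}, and let $\ell$ be the vertical ray entering $R$ at its lowest vertex. Every twist fixes at least one of the two sides of $R$ at that vertex, so $\ell$ is the same ray in all of the tilings.

Consider the initial tiling, or the tiling in the middle of a round. Develop $R$ with vertices $0,e_2,e_3,e_2+e_3$, and put $H=y_2+y_3$. Since $w_4>w_3$, the triangle with vertices $e_2$, $e_2+e_3$, $(-w_2,H)$ lies in the adjacent copy of $Q$. Since $w_1>w_2$, the triangle with vertices $e_3$, $e_2+e_3$, $(w_3,H)$ lies in the adjacent copy of $P$. Together with $R$, these triangles form a convex pentagon whose only singular points are the vertices of $R$. Hence every point of $R$ other than a vertex is joined to $\ell(t)$, for some $0<t<H$, by a horizontal segment in $Y\setminus\Sigma$ of length at most $w_2+w_3$.

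In the initial tiling, the horizontal crossings of the cylinder $Q$ have length $w_4+w_3y_4/y_3\le w_3+w_4$. As $0<y_4<y_3$, none of them is a saddle connection. So each has an endpoint on a side of $R$ which is not a vertex. In the middle of the last round, the same holds for the crossings of $P$, with length at most $w_1+w_2$, because $0<y_1<y_2$. At that moment we also have $H<2y_2$.

Since there are no further classes, the good tiles cover all of $Y$. By Lemma~\ref{lemmRounds}, every point of $Y$ off their sides is therefore joined to some $\ell(t)$ by a horizontal segment in $Y\setminus\Sigma$ of length less than $8\delta/t$. Both $t$ and these lengths are bounded. Move $\ell$ slightly to the right and extend it slightly downward, so that it becomes the trajectory of an admissible point. This shows that $Y$ is $(1,9\delta)$-covered. Its area is at least $1/2$, so this case is complete.

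\subsection{Case: arbitrary $\pi$}
Let $\pi$ act on $k$ letters. By~\cite{Ra}, we may move within its Rauzy class and assume that $\pi(1)=k$ and $\pi(k)=1$. If $\pi$ were increasing on $\{2,\dots,k-1\}$, it would exchange at most three blocks and would have genus one. So there are $1<i<j<k$ with $\pi(i)>\pi(j)$, and $\pi$ reverses the order of the letters $1,i,j,k$.

By the previous case, there is a minimal exchange $S$ of four intervals, with permutation $(4\,3\,2\,1)$, for which the conclusion of the theorem holds. Give its four lengths to $\lambda_1,\lambda_i,\lambda_j,\lambda_k$, and put $\lambda_a=0$ for the other letters. Form the usual suspension polygon, with sides $(\lambda_a,1)$ for $a<k$ and $(\lambda_k,1-k)$. The upper broken line lists them in their natural order and the lower one in the order given by $\pi$. These lines lie on opposite sides of the horizontal diagonal $J=(0,1)$, and all their vertical sides point upward. So the polygon is simple. It is a limit of suspension polygons with positive lengths, and hence it defines a surface $Y\in\cH_\pi$.

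The vertical return map to $J$ is $S$. Up to finitely many vertical segments, $Y$ is the union of four rectangles free of singularities, standing on the four open intervals $J_a$ exchanged by $S$. Let $h$ be the largest of their heights.

Fix $\e>0$ and an endpoint of some $J_a$. Consider those $y$ such that, for some $n\ge1$, the point $S^ny$ lies in $J_a$ within $\e/n$ of that endpoint. They contain a dense open set. Indeed, finitely many forward images of any open interval cover $J$, and one of these images contains a one-sided neighborhood of the endpoint in $J_a$. We can thus choose an admissible $y$ which has this property for all eight endpoints and satisfies $\liminf n|S^ny-x|=0$ for all $x\in J$.

By compactness, each $J_a$ is now covered by finitely many intervals $(S^ny-\e/n,\,S^ny+\e/n)$ with centers in $J_a$. After its $n$-th return, the trajectory of $y$ runs through the full height of the corresponding rectangle, and it does so before time $(n+1)h\le2nh$. Therefore $Y$ is $(1,2h\e)$-covered. Since $Y$ does not depend on $\e$, the proof is complete.

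\section{A proof of Theorem~\ref{thmCover}}

We find a deck transformation which no short loop can realize. Nilpotent covers are used in a related way by Malestein and Putman~\cite{MP}.

Let $X$ be a surface of genus two and area one with a direction containing both a cylinder and a minimal component; for example, glue two suitable tori along a slit. Let $a_1,b_1,a_2,b_2$ be standard generators of $\pi_1(X)$. Put $H=H_1(X;\mathbb F_3)$ and $\Omega=a_1\wedge b_1+a_2\wedge b_2$. Give $F=H\times(\bigwedge^2H/\langle\Omega\rangle)$ the product
\[(u,s)(u',s')=(u+u',\ s+s'+u\wedge u').\]
This is a group of exponent three, in which the commutator of $(u,s)$ and $(u',s')$ is the central element $(0,2u\wedge u')$. Sending each generator $u$ to $(u,0)$ defines a surjection $\pi_1(X)\to F$. Let $\widetilde X$ be the corresponding unbranched cover. It also has a nonperiodic direction containing a cylinder, so by (T3) its orbit closure has rank at least two.

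Put $s_0=a_1\wedge a_2-b_1\wedge b_2$, and let $\sigma=(0,s_0)$, a central element of $F$. We claim that a loop in $X$ which maps to $\sigma$ meets every nonseparating simple closed curve $\gamma$. The group $\pi_1(X\setminus\gamma)$ has three generators, whose classes span a three-dimensional subspace $U\subset H$. An element $(0,s)$ of its image in $F$ is therefore a product of commutators of these generators, so $s\in\bigwedge^2U+\langle\Omega\rangle$. Every element of $\bigwedge^2U$ has zero wedge square. However, for all $t\in\mathbb F_3$,
\[(s_0+t\Omega)\wedge(s_0+t\Omega)=2(1+t^2)\,a_1\wedge b_1\wedge a_2\wedge b_2\ne0.\]
This proves the claim.

Let $p\in\widetilde X$ and $g\in SL_2(\RR)$. A path from $p$ to $\sigma p$ in $g\widetilde X$ projects to a loop in $gX$ which maps to $\sigma$. Closed geodesics have nonzero holonomy and so are nonseparating. The loop therefore meets every closed geodesic in the cylinder given by (T1), and its length is at least $1/L$.

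Now make $\psi$ vertical and let $p$ be admissible. For large $t$, take $g=\diag(T,1/T)$ with $T=2Lt$. The path which follows the trajectory from $p$ to $\phi_t(p)$ and then goes to $\sigma p$ gives
\[1/L\le t/T+T\,d(\phi_t(p),\sigma p).\]
Thus $t\,d(\phi_t(p),\sigma p)\ge1/(4L^2)$, and $\sigma p\in\Ba_\psi(p)$. The proof is complete.

\begin{rema}
In Theorem~\ref{thmMain}(b), almost every direction cannot be replaced by every direction: if $p$ lies on a closed trajectory, then $\Ba_\psi(p)$ is the complement of that trajectory.
\end{rema}

\begin{rema}
The least possible $r$ is $1$ for components of strata and is at least $2$ for the surface of Theorem~\ref{thmCover}. We have not determined it for a general orbit closure.
\end{rema}

\end{document}
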